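\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hdg}{\operatorname{Hdg}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\TCH}{\mathcal{T}\!\CH}
\newcommand{\Cbul}{C^{[\bullet]}}
\newcommand{\eps}{\epsilon}
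\newcommand{\pa}{\partial}

\newtheorem{introthm}{Theorem}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}

\begin{document}

\title[Completeness of Polishchuk's relations]{Completeness of Polishchuk's relations among the cycles generated in small codimension on a very general Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the Jacobian of a very general complex curve of genus $g$. Polishchuk conjectured that an explicit ideal $I_g$ contains all relations, modulo algebraic equivalence, between the tautological classes $p_1,p_2,\ldots$ on $J$. We prove that $I_g$ contains every relation, of any codimension and any Beauville level, that results from deforming arbitrary cycles of codimension at most $g/2$, or of level less than $g/3$, and then applying intersection products, Pontryagin products and the Fourier transform. In particular, we determine the tautological rings of $J$ and of the symmetric powers of the curve modulo the equivalences obtained by moving points. The proof uses a connectivity theorem for powers of the curve, a degeneration to chains of elliptic curves, and linear forms built from iterated integrals. The conjecture for unrestricted algebraic equivalences remains open.
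\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\geq 2$, embedded in its Jacobian $J$ by means of a point $p_0$. Chow groups have rational coefficients. We write $\cF$ for the Fourier transform and $\CH(J)=\oplus\,\CH^i_{(j)}(J)$ for Beauville's decomposition, and we call $j$ the level. Then $\cF[C]=p_1+p_2+\cdots$ with $p_n\in\CH^n_{(n-1)}(J)$. Beauville \cite{B} showed that the $p_n$ generate the tautological ring of $J$ modulo algebraic equivalence.

Give $x_n$ degree $n$, and consider on $\Q[x]=\Q[x_1,x_2,\ldots]$ the operator
$$
D=-g\,\pa_{x_1}+\frac12\sum_{m,n\geq1}\binom{m+n}{m}x_{m+n-1}\,\pa_{x_m}\pa_{x_n}\, .
$$
Let $I_g$ be the smallest $D$-stable subspace containing all monomials of degree $\geq g$ other than $x_1^g$. Polishchuk \cite{P} proved that $I_g$ is an ideal and that $Q(p)=Q(p_1,p_2,\ldots)$ is algebraically trivial for $Q\in I_g$. He conjectured the converse for very general $C$. Put $R_g=\Q[x]/I_g$.
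\medskip

\noindent
{\bf The main result.} Let $\cS\subset\CH(J)$ be the smallest $\cF$-stable subalgebra that contains the $p_n$, the group $\Pic^0(J)$, and the \emph{whole} of $\CH^i_{(j)}(J)$ whenever $i+j<g$. Let $\cN$ be the smallest $\cF$-stable ideal of $\cS$ that contains $\Pic^0(J)$ and all algebraically trivial elements of these groups $\CH^i_{(j)}(J)$.

The ring $\cS$ is closed under Pontryagin product, under translations and under all $[N]^*$ and $[N]_*$. It contains every cycle of codimension $\leq g/2$, every cycle of level $<g/3$, and every $0$-cycle. The ideal $\cN$ consists of algebraically trivial classes, and it contains all algebraically trivial cycles of these three kinds. (Use that $\cF$ exchanges $\CH^i_{(j)}$ and $\CH^{g-i+j}_{(j)}$, and that $\CH^i_{(i)}$ is spanned by products of classes in $\Pic^0(J)$.) The varieties that parametrize these equivalences are arbitrary. The following is Thm.~\ref{main} below.

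\begin{introthm}\label{intro-main}
Let $C$ be very general, and let $Q\in\Q[x]$. Then $Q(p)\in\cN$ if and only if $Q\in I_g$. Thus $R_g$ embeds into $\cS/\cN$.
\end{introthm}

There is no restriction on the codimension or the level of $Q$. For instance, in genus $8$ the class $p_3^2$, of codimension $6$ and level $4$, is not in $\cN$; compare the list of relations in \cite{P}, Section~2.6.

Theorem~\ref{intro-main} falls short of Polishchuk's conjecture, because we do not know that every algebraically trivial tautological class lies in $\cN$. This holds by definition for $i+j<g$, and hence in the Fourier dual range, so there the conjecture follows. In the remaining range, the theorem shows that a counterexample would require a family of cycles that cannot be assembled from the ones above by the usual operations.
\medskip

\noindent
{\bf Tautological rings.} Moonen and Polishchuk \cite{MP} study the Pontryagin ring of $\Cbul=\amalg_n\, C^{[n]}$, the union of the symmetric powers. Its tautological subring $\TCH_*(\Cbul)$ is generated by the classes $\Delta_{n,*}(a)$, where $a\in\CH(C)$ and $\Delta_n\colon C\to C^{[n]}$ is the diagonal. They prove that it is a polynomial ring in two variables over its image $\TCH_*(J)$ in $\CH(J)$. For very general $C$ we determine what is left of these rings once all points of $C$ are identified (Cor.~\ref{taut}).

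\begin{introthm}\label{intro-taut}
Let $C$ be very general. Let $\mathfrak b\subset\TCH_*(\Cbul)$ be the ideal generated by the classes $\Delta_{n,*}(a)$ with $a$ a divisor of degree $0$, and let $\mathfrak a$ be its image in $\TCH_*(J)$. Then
$$
\TCH_*(J)/\mathfrak a\cong R_g\qquad\text{and}\qquad \TCH_*(\Cbul)/\mathfrak b\cong R_g[t,u]\, .
$$
\end{introthm}

In particular, the relations that Herbaut \cite{H} and van der Geer--Kouvidakis \cite{GK} attach to a linear system follow from Polishchuk's whenever the general curve carries such a system. Indeed, they hold modulo $\mathfrak a$ by \cite{MP}, Thm.~9.1.
\medskip

\noindent
{\bf The method, and earlier work.} Previous results towards the conjecture concern individual classes. For very general $C$, Ceresa \cite{Ce} proved that $p_2$ is algebraically nontrivial if $g\geq3$, and Fakhruddin \cite{F} proved this for $p_3$ if $g\geq 11$. Voisin \cite{V}, building on work of Ikeda, treated $p_{s+1}$ for $g>s(s+3)/2$.

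Our proof has three parts. First we spread out the generators of $\cS$ over a base dominating $\cM_g$, and show that their cohomology classes are polynomials in the $p_n$ whose coefficients behave like products of classes in $\Pic^0$. The strategy is that of Nori's connectivity theorem \cite{N}, applied here to configuration spaces of points on $C$.

Next we specialize to chains of $g$ elliptic curves with moving nodes, and extract holomorphic forms on the base in the manner of Mumford. Degeneration to compact type was used for such questions by Fakhruddin \cite{F}, Yin \cite{Y} and Drakengren \cite{Dr}. The chains are algebraic counterparts of the nested bounding pairs of Church and Farb \cite{CF}.

This leaves a problem in an exterior algebra, whose solution (Thm.~\ref{model}) is the main new point. A linear form on $R_g$ gives a reparametrization invariant of plane curve germs, in the sense of Demailly \cite{De}. This invariant is the leading Taylor coefficient of a combination of Chen's iterated integrals. From that combination we build a linear form on the exterior algebra, and the vanishing of the lower Taylor coefficients implies that it kills the image of $\cN$.

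The count behind the description of the invariants goes back to Feigin and Fuchs \cite{FF}. It is closely tied to the rational hit conjecture, treated by Dotsenko \cite{Do}. Chaput, Dos Santos Ferreira and F\'eray \cite{CDF} have recently described reparametrization invariants explicitly. We claim no novelty for Lemma~\ref{count} and Prop.~\ref{chen}, and prove them to keep the paper self-contained.

\subsection{Notation}
We write $\iota\colon C\to J$ for the embedding and $\theta$ for the symmetric theta class. We normalize $\cF$ as in \cite{P}. If $\ell\in\CH^1(C\times J)$ is the pull-back of the Poincar\'e class, then $p_n=\pr_{J,*}(\ell^{n+1})/(n+1)!$ for $n\geq 1$, and $p_1=-\theta$. A class on an abelian scheme has \emph{weight} $k$ if every $[N]^*$ multiplies it by $N^k$; so $\CH^i_{(j)}$ has weight $2i-j$. A (pointed) curve is \emph{very general} if its moduli point lies on no proper subvariety defined over $\overline\Q$.

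\section{Polishchuk's ring and iterated integrals}

The aim of this section is to express each linear form on $R_g$ as the leading coefficient of a combination of iterated integrals that vanishes to order $g$. The statement needed later is Cor.~\ref{leading}.
\bigskip

Consider formal paths $\gamma(t)=(z(t),w(t))$ starting at the origin, and write $z'=\sum_{k\geq0}u_kt^k$ and $w'=\sum_{k\geq0}v_kt^k$. An \emph{invariant of weight $g$} is a polynomial $I$ in the $u_k$ and $v_k$, with rational coefficients, such that $I(\gamma\circ h)=h'(0)^gI(\gamma)$ for all formal reparametrizations $h$ fixing $0$. If $u_0\neq0$, the path traces a graph
$$
w=W(z)=\sum_{n\geq1}y_n\frac{z^n}{n!}\, .
$$
The $y_n$ are polynomials in the $u_k$, $v_k$ and $u_0^{-1}$, and do not depend on the parametrization. For $\lambda\in R_g^\vee$ define
$$
H_\lambda(y)=\lambda\Bigl(\exp\sum_n y_nx_n\Bigr)\in\Q[y_1,y_2,\ldots]\, .
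$$

\begin{lem}\label{regular}
The function $I_\lambda=u_0^gH_\lambda(y)$ is an invariant of weight $g$.
\end{lem}

\begin{proof}
We only have to exclude a pole along $u_0=0$. Let $\delta=\sum v_k\,\pa/\pa u_k$, the derivation induced by the shear $(z,w)\mapsto(z+\eps w,w)$. Then $\delta u_0=y_1u_0$ and $\delta W=-WW'$, that is,
$$
\delta y_N=-\frac12\sum_{m+n=N+1}\binom{m+n}{m}y_my_n\, .
$$
Comparison with the formula for $D$ gives $\delta I_\lambda=-I_{\lambda\circ D}$. Since $D$ is nilpotent on $R_g$, a power of $\delta$ kills $I_\lambda$. But if a function has a pole of order $e>0$ along $u_0=0$, its image under $\delta$ has a pole of order exactly $e+1$, the leading coefficient being multiplied by $-ev_0$. So there is no pole.
\end{proof}

For $\xi\in\Q[s]$ and $f\in\Q[s_1,\ldots,s_r]$, put $\dv_\xi f=\sum_i\pa_{s_i}\bigl(\xi(s_i)f\bigr)$. Let $N(c,r)$ be the quotient of $\Q[s_1,\ldots,s_r]$ by the span of all $\dv_\xi f$ with $\xi\in s^c\Q[s]$. It is a graded vector space. Write $(a)_r=a(a+1)\cdots(a+r-1)$.

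\begin{lem}\label{count}
For $c\geq2$ we have $\dim N(c,r)=(c-1)_r$. In particular, $\dim N(2,n)=n!$.
\end{lem}

\begin{proof}
The case $r=0$ is clear. Assume the lemma for all $c$ and at most $r$ variables, and call the next variable $t$. Let $M$ be the quotient of $\Q[t,s_1,\ldots,s_r]$ by the span of the $\dv_\xi f$ with $\xi\in s^c(s-t)\Q[s,t]$, where $\dv$ differentiates only the $s_i$. It is a graded $\Q[t]$-module. As $s^c\Q[s,t]=\Q[t]s^c\oplus s^c(s-t)\Q[s,t]$, the space $N(c,r+1)$ is the quotient of $M$ by the classes of the polynomials
$$
\eta(f)=\pa_t(t^cf)+\dv_{s^c}f\, .
$$
We have $M/tM=N(c+1,r)$, so $M$ is generated by $(c)_r$ elements.

Choose a subset $S$ of the $r$ variables, an element $\mu$ of a fixed homogeneous basis of $N(c,|S|)^\vee$, and an ordering $s_{i_1},\ldots,s_{i_e}$ of the remaining variables. Apply $\mu$ in the variables $S$, and set
$$
\pi(f)=\int_{0<s_{i_1}<\cdots<s_{i_e}<t}\mu(f)\ \in\Q[t]\, .
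$$
If $s^c$ divides $\xi$, the vector field $\sum\xi(s_i)\pa_{s_i}$ is tangent to every facet of this simplex except possibly $s_{i_e}=t$. Stokes' formula therefore shows that $\pi$ factors through $M$, and that
\begin{equation}\label{period}
\pi(\eta f)=\pa_t\bigl(t^c\pi(f)\bigr)\, .
\end{equation}

The number of these $\Q[t]$-linear forms is $\sum_a\binom ra(c-1)_a\,(r-a)!=(c)_r$. At $t=1$ they are compactly supported distributions on $\mathbb R^r$, and they are linearly independent. Indeed, in a relation choose a term with $S$ minimal; near an interior point of its simplex only terms with the same $S$ and the same ordering are present, and their $\mu$ are independent.

Hence $M$ is free of rank $(c)_r$, and the forms $\pi$ have no common kernel. By \eqref{period}, $\eta$ descends to $M$. It is injective there, because $t^c\pi(f)$ is constant only if it is zero. Since $\eta$ is homogeneous of degree $c-1$, its cokernel has dimension $(c-1)(c)_r=(c-1)_{r+1}$.
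\end{proof}

For a word $\varphi$ in two letters $A$, $B$, define the iterated integral $\langle\varphi\rangle(t)$ along $\gamma$ by
$$
\langle\emptyset\rangle=1\, ,\qquad \langle A\varphi\rangle=\int_0^t\langle\varphi\rangle\,dz\, ,\qquad \langle B\varphi\rangle=\int_0^t\langle\varphi\rangle\,dw\, .
$$
We extend this linearly to the space $\Q\langle A,B\rangle$ spanned by the words.

\begin{prop}\label{chen}
For every invariant $I$ of weight $g$ there is a $\varphi\in\Q\langle A,B\rangle$ such that $\langle\varphi\rangle=I(\gamma)\,t^g+O(t^{g+1})$ for all $\gamma$.
\end{prop}

\begin{proof}
We may assume that $I$ is homogeneous of degree $n$ in the $u_k$, $v_k$. Put $V=\Q^2$. By polarization, $I(\gamma)=\tilde I\bigl(\gamma'(s_1)\otimes\cdots\otimes\gamma'(s_n)\bigr)$ for a unique symmetric linear form $\tilde I$ on $\Q[s_1,\ldots,s_n]\otimes V^{\otimes n}$, concentrated in degree $g-n$. The reparametrization $t\mapsto t+\eps\xi(t)$ changes $\gamma'$ by $\eps(\xi\gamma')'$. So $\tilde I\circ\dv_\xi=0$ for $\xi\in s^2\Q[s]$, and $\tilde I\in N(2,n)_{g-n}^\vee\otimes (V^\vee)^{\otimes n}$.

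Let $G$ be the space of linear combinations of the $n!$ simplices $0<s_{i_1}<\cdots<s_{i_n}<t$. Let $G^d$ consist of those $\chi$ with $\int_\chi f=0$ whenever $\deg f<d$. Then $\cap_d\, G^d=0$. Stokes' formula gives $\int_\chi\dv_\xi f=\xi(t)\,\pa_t\int_\chi f$ for $\xi\in s^2\Q[s]$. Hence integration of polynomials of degree $d$, at $t=1$, defines injections
$$
G^d/G^{d+1}\longrightarrow N(2,n)_d^\vee\, .
$$
By Lemma~\ref{count} they are all bijective. Lift $\tilde I$ to $G^{g-n}\otimes(V^\vee)^{\otimes n}$. The value of the lift on $\gamma'(s_1)\otimes\cdots\otimes\gamma'(s_n)$ is a combination of iterated integrals with the required expansion.
\end{proof}

\begin{cor}\label{leading}
For every $\lambda\in R_g^\vee$ there is a $\varphi\in\Q\langle A,B\rangle$ such that along the path $(z,W(z))$ we have $\langle\varphi\rangle=H_\lambda(y)\,z^g+O(z^{g+1})$. \qed
\end{cor}

\section{The algebra of a chain of elliptic curves}

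Here we prove the algebraic statement to which Theorem~\ref{intro-main} will be reduced, and we check that the subspaces involved are stable under Fourier transform. The geometric meaning of the notation appears in Section~\ref{final}.
\bigskip

Let $\bA$ be the exterior algebra over $\C$ on generators $\tau_l$, $a_l$, $b_l$, for $1\leq l\leq g$. Put
$$
\theta_l=a_lb_l\, ,\qquad \eps_l=\tau_la_l\, ,\qquad f_l=\eps_1+\cdots+\eps_{l-1}\, .
$$
These elements are central, and $\theta_l^2=\eps_l^2=\theta_l\eps_l=0$. For a power series $F(z)$ let
$$
P(F)=\sum_{l=1}^g\theta_l\,F(f_l)\, ,\qquad\text{and put}\qquad P_n=P\bigl(z^{n-1}/(n-1)!\bigr)\, .
$$
Let $\bE\subset\bA$ be spanned by the monomials $\tau_Sa_{S'}$ with $|S|=|S'|$, and $\bE^+$ by those with $|S|=|S'|>0$. Define
$$
\bM=\bE[P_1,P_2,\ldots]\qquad\text{and}\qquad \bM^+=\bE^+\cdot\bM\, .
$$

\begin{thm}\label{model}
If $Q\in\Q[x]$ and $Q(P_1,P_2,\ldots)\in\bM^+$, then $Q\in I_g$.
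\end{thm}

\begin{proof}
Fix $\lambda\in R_g^\vee$. It suffices to construct a linear form $\alpha$ on $\bA$ that vanishes on $\bM^+$ and satisfies $\alpha\bigl(Q(P)\bigr)=g!\,\lambda(Q)$ for all $Q$.

Take $\varphi$ as in Cor.~\ref{leading}. Let $\pa_A$ be the operator on $\Q\langle A,B\rangle$ that removes an initial letter $A$ from a word and kills all other words; define $\pa_B$ likewise. Let $e$ denote the coefficient of the empty word. For $\omega=(\omega_1,\ldots,\omega_g)\in\{1,\theta,\eps\}^g$, let $[\omega]\colon\bA\to\C$ be the coefficient of the monomial whose $l$th factor is $1$, $\theta_l$ or $\eps_l$, according to $\omega_l$. With $d_1=\pa_A$, $d_\theta=\pa_B$ and $d_\eps=\id$, we set
$$
\alpha=\sum_\omega\; e\bigl(d_{\omega_1}\cdots d_{\omega_g}\varphi\bigr)\cdot[\omega]\, .
$$

Let $c_1,\ldots,c_g$ be indeterminates, put $F=W'$, and consider the generating function
$$
\Psi=\prod_l(1+c_l\eps_l)\cdot\exp\Bigl(\sum_ny_nP_n\Bigr)=\prod_l(1+c_l\eps_l)\bigl(1+\theta_lF(f_l)\bigr)\, .
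$$
We have $\Psi=\Psi_1(0)$, where
$$
\Psi_l(z)=\prod_{i\geq l}(1+c_i\eps_i)\bigl(1+\theta_iF(z+\eps_l+\cdots+\eps_{i-1})\bigr)\, .
$$
Taylor's formula and $\theta_l\eps_l=\eps_l^2=0$ give
$$
\Psi_l=\bigl(1+\theta_lF(z)+\eps_l(\pa_z+c_l)\bigr)\Psi_{l+1}\, ,\qquad\Psi_{g+1}=1\, .
$$
Thus $[\omega]\Psi$ is the value at $z=0$ of $O_1\cdots O_g(1)$, where $O_l$ is $1$, $F$ or $\pa_z+c_l$, according to $\omega_l$. Summing over $\omega$ we get
$$
\alpha(\Psi)=e\bigl((\nabla+c_1)\cdots(\nabla+c_g)\,\varphi\bigr)\big|_{z=0}\, ,\qquad\text{where }\nabla=\pa_z+\pa_A+F\pa_B\, .
$$

Now take iterated integrals along $(z,W(z))$, and extend $\langle\ \rangle$ linearly to combinations $\psi$ of words whose coefficients are power series in $z$. By definition of the integrals, $\pa_z\langle\psi\rangle=\langle\nabla\psi\rangle$ and $\langle\psi\rangle|_{z=0}=e(\psi)|_{z=0}$. Therefore
$$
\alpha(\Psi)=(\pa_z+c_1)\cdots(\pa_z+c_g)\langle\varphi\rangle\big|_{z=0}=g!\,H_\lambda(y)\, ,
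$$
since $\langle\varphi\rangle$ vanishes to order $g$. The right-hand side does not involve the $c_l$. Comparing coefficients, we find for all $Q$ that $\alpha\bigl(Q(P)\bigr)=g!\,\lambda(Q)$, and that $\alpha\bigl(\prod_{l\in S}\eps_l\cdot Q(P)\bigr)=0$ if $S\neq\emptyset$.

Finally, grade $\bA$ by $\Z^g$, giving $\tau_l$ and $b_l$ the $l$th basis vector as degree, and $a_l$ its negative. The $P_n$ have degree $0$, and $\alpha$ vanishes outside degree $0$. So $\alpha$ also kills $\tau_Sa_{S'}Q(P)$ for $S\neq S'$.
\end{proof}

\begin{ex}
For $g=3$ take $\varphi=BA-AB$. Then $\langle\varphi\rangle=\int(z\,dw-w\,dz)=y_2z^3/6+\cdots$, and $\alpha(P_2)=1$. Thus the Ceresa class is detected by the area between a plane arc and its chord.
\end{ex}

Put $L=\sum_l\pa_{b_l}\pa_{a_l}$, with the sign chosen so that $L\theta_l=1$. Let $[-1]^*$ be the involution of $\bA$ that changes the signs of all $a_l$ and $b_l$.

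\begin{lem}\label{stable}
Both $\bM$ and $\bM^+$ are stable under $L$, under $[-1]^*$, and under multiplication by $P_1$.
\end{lem}

\begin{proof}
Only $L$ needs an argument. It is a second order operator. So its value on a product of even elements is determined by its values on the factors and by the brackets $\{X,Y\}=L(XY)-XL(Y)-YL(X)$ of pairs of factors. For $\kappa\in\bE$ we have
$$
L\kappa=0\, ,\qquad LP(F)=\sum_lF(f_l)\in\bE\, ,\qquad \{\kappa,P(F)\}=-\sum_l a_l\,\pa_{a_l}(\kappa)\,F(f_l)\in\bE^+\, .
$$
Let $\hat F$ be the primitive of $F$ that vanishes at $0$. Then $\sum_{i<l}\eps_iF(f_i)=\hat F(f_l)$ by telescoping, and so
$$
\{P(F),P(G)\}=-P\bigl(2FG+\hat FG'+F'\hat G\bigr)\, .
$$
These formulas show that $L\bigl(\kappa P(F_1)\cdots P(F_r)\bigr)$ lies in $\bM$, and in $\bM^+$ if $\kappa\in\bE^+$.
\end{proof}

\section{Hodge classes on general families of Jacobians}\label{hodge}

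In this section we describe the cohomology classes of the generators of $\cS$ in families; see Thm.~\ref{structure}. We allow any base that is smooth over a suitable open part of $\cM_g$, so that the parameter space of an algebraic equivalence can be made part of the base.
\bigskip

For a smooth quasi-projective variety $X$, let $\Hdg^c(X)$ be the space of rational classes of type $(c,c)$ in $W_{2c}H^{2c}(X)$. These are the restrictions of the Hodge classes of a smooth compactification. They are preserved by products, pull-backs and proper push-forwards. We use the standard properties of weights from \cite{D}.

Let $\pi\colon\cC\to B$ be a family of smooth curves of genus $g$ with a section $p_0$, over a smooth connected quasi-projective base. Let $\cJ$ be its Jacobian, and $\cC^k$ its $k$th fibre power. We call the family \emph{general} if $B\to\cM_g$ is smooth and if, for each fibre $C$ and each $d\leq g$, the divisors with $h^0\geq2$ have codimension at least $g-d+1$ in $C^d$. By the Brill--Noether theorem, the last condition holds on a dense open subset of $\cM_g$.

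\begin{prop}\label{nori}
Let the family be general, and assume that $c<k$ and $3c-k<g$. Then $\Hdg^c(\cC^k)$ is spanned by the pull-backs of $\Hdg^c(\cC^{k-1})$ under the $k$ projections and the push-forwards of $\Hdg^{c-1}(\cC^{k-1})$ under the inclusions of the diagonals $x_a=x_b$.
\end{prop}

\begin{proof}
Let $K=\{1,\ldots,k\}$, $K_0=\{1,\ldots,c+1\}$ and $r=k-c-1$. For $I\subset K$, let $U_I\subset\cC^I$ be the open set where the points $x_a$ with $a\in I\cap K_0$ are distinct. Given complexes $F_I$ with compatible maps $F_I\to F_{I'}$ for $I\subset I'$, their \emph{total cofibre} is the total complex of
$$
F_\emptyset\to\cdots\to\oplus_{|I|=k-1}F_I\to F_K\, ,
$$
with $F_K$ in column $0$.
\medskip

\noindent
\emph{Step 1. Logarithmic forms.} On $\cC^I$ consider the vector bundle $\cE_I$ with fibres
$$
H^0\Bigl(C,\omega_C^2\bigl(\textstyle\sum_{a\in I\cap K_0}x_a\bigr)\Bigr)\, .
$$
It is pulled back from the fibre power, indexed by $I\cap K_0$, of the universal curve over $\cM_g$. There it contains the cotangent bundle, and equals it off the diagonals. At a general point of $x_a=x_b$ it has one more generator, with polar part $dz^2/(z-x_a)(z-x_b)$, which corresponds to $d\log(x_a-x_b)$.

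Let $\Omega^1_I$ be obtained from $\Omega^1_{\cC^I}$ by pushing out along this inclusion. It is a vector bundle, with a filtration whose graded pieces are
$$
\cE_I\, ,\qquad \Omega^1_{B/\cM_g}\, ,\qquad \oplus_{a\in I\setminus K_0}\,\pr_a^*\,\omega_{\cC/B}\, .
$$
Outside codimension $2$ it is the sheaf of forms with logarithmic poles along the complement of $U_I$. By Hartogs' theorem, the bundles $\Omega_I^j=\wedge^j\Omega_I^1$ form a subcomplex of the direct image of $\Omega^\bullet_{U_I}$. It contains $\Omega^\bullet_{\cC^I}$. The complexes and the filtrations are compatible with pull-back for $I\subset I'$.
\medskip

\noindent
\emph{Step 2. The total cofibre of $R\Gamma(\cC^I,\Omega_I^{\geq c})$ has no cohomology in degrees $\leq2c$.} We may replace $\Omega_I^{\geq c}$ by a graded piece
$$
\wedge^d\cE_I\otimes\Omega^e_{B/\cM_g}\otimes\bigotimes_{a\in S}\pr_a^*\,\omega_{\cC/B}\;[-j]\, ,\qquad S\subset K\setminus K_0\, ,\quad j=d+e+|S|\geq c\, ,
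$$
understood to be zero if $S\not\subset I$. We may further replace $\wedge^d\cE_I$ by $\cE_I^{\otimes d}$, of which it is a natural direct summand. By base change it is enough to prove the vanishing over each point of $B$, and we can drop the factor $\Omega^e_{B/\cM_g}$.

Let $C$ be the fibre. The bundle $\cE_I^{\otimes d}$ is the derived direct image, from $C^d\times C^I$, of $(\omega_C^2)^{\boxtimes d}$ twisted by the diagonals joining a factor of $C^d$ to a factor indexed by $I\cap K_0$. We push forward to $C^d$ instead, and use the K\"unneth formula. Each $a\in K_0$ contributes the complex $V$ on $C^d$ whose fibre at a divisor $Z$ is the cone of $\C\to R\Gamma(C,\cO(Z))$. Thus
$$
V=\bigl[H^0(\cO_Z(Z))\to H^1(C,\cO)\bigr]\, ,
$$
a complex of vector bundles in degrees $0$ and $1$. Each $a\in S$ contributes $R\Gamma(C,\omega_C)$, and each of the other $r-|S|$ indices contributes $H^1(C,\cO)[-1]$. So it suffices to show that
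\begin{equation}\label{vanish}
H^q\bigl(C^d,(\omega_C^2)^{\boxtimes d}\otimes V^{\otimes(c+1)}\bigr)=0\qquad\text{for}\quad 0\leq q\leq 2c-j-r+|S|\, .
\end{equation}

For such $q$ we have $q\leq c$ and $q+d\leq2c-r=3c-k+1\leq g$. Let $Y\subset C^d$ be the locus where $h^0(Z)\geq 2$. Its codimension is at least $g-d+1>q$. Off $Y$ the map defining $V$ is fibrewise injective, so $V^{\otimes(c+1)}$ has cohomology only in degree $c+1$. Suppose its lowest nonzero cohomology sheaf were in a degree $q'\leq q$. This sheaf is supported on $Y$, so it equals the local cohomology sheaf $\mathcal H_Y^{q'}(V^{\otimes(c+1)})$. But for a complex of vector bundles in degrees $\geq0$ on a smooth variety, local cohomology vanishes below the codimension of $Y$. This proves \eqref{vanish}.
\medskip

\noindent
\emph{Step 3. Weights.} Let $\gamma\in\Hdg^c(\cC^k)$. It comes from $H^{2c}(\cC^k,\Omega^{\geq c}_{\cC^k})$. By Steps~1 and~2, its image in the cohomology of the total cofibre of the $R\Gamma(U_I,\C)$ is zero. That cohomology is the abutment of a spectral sequence of mixed Hodge structures with
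$$
E_1^{-p,n}=\oplus_{|I|=k-p}\,H^n(U_I)\, .
$$
The differential $d_p$ arriving at $E_p^{0,2c}$ starts from a subquotient of $E_1^{-p,2c+p-1}$, which has weights $>2c$ if $p\geq2$. Hence $\gamma|_{U_K}$ lies in the image of $d_1$. By strictness it is a sum of pull-backs from the spaces $W_{2c}H^{2c}(U_I)$ with $|I|=k-1$, and these are quotients of $W_{2c}H^{2c}(\cC^I)$.

The kernel of $W_{2c}H^{2c}(\cC^k)\to H^{2c}(U_K)$ is spanned by the Gysin images of $W_{2c-2}H^{2c-2}$ of the removed diagonals. So $\gamma$ is in the image of the sum of the pull-back and Gysin maps on lowest weight parts. This is a morphism of polarizable pure Hodge structures. By semisimplicity, $\gamma$ has a preimage that is a Hodge class.
\end{proof}

Let $\cW\subset\Hdg^*(\cJ)$ be the subring spanned by the homogeneous classes whose weight (for the action of $[N]^*$) is at most their codimension. Let $\cW^+$ be its part of positive codimension, so that $\cW=\Q\oplus\cW^+$. The classes $\ell$ and $p_n$ are defined in families. Put $\cP=\cW[p_1,p_2,\ldots]$.

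\begin{thm}\label{structure}
Let the family be general. If $\Gamma\in\Hdg^i(\cJ)$ has weight $2i-j$, with $i+j<g$, then $\Gamma\in\cP$.
\end{thm}

\begin{proof}
Let $\pr$ denote any of the projections $\cC^k\times_B\cJ\to\cJ$. Let $\cK\subset\Hdg^*(\cC\times_B\cJ)$ be the $\cP$-algebra generated by $\ell$ and the class $[p_0]$ of the section. We have $\pr_*\cK\subset\cP$. Indeed, $\ell\cdot[p_0]=0$, the powers of $[p_0]$ push forward to classes from $B$, and $\pr_*\ell^m$ is $m!\,p_{m-1}$ for $m\geq2$ and zero for $m\leq 1$. For $\gamma\in\Hdg^c(\cC^k)$ and $\kappa_1,\ldots,\kappa_k\in\cK$, put
$$
\Phi(\gamma;\kappa_1,\ldots,\kappa_k)=\pr_*\Bigl(\gamma\cdot\prod_a\kappa_a(x_a)\Bigr)\, ,
$$
where $\kappa_a(x_a)$ is the pull-back of $\kappa_a$ through the $a$th factor.

We claim that this class lies in $\cP$ if $3c-k<g$ and $\pr_*\kappa_a=0$ for all $a$. If $k\leq c$, it is a $\cP$-linear combination of classes $\Phi(\gamma';\ell^{m_1},\ldots,\ell^{m_k})$, with $\gamma'$ of codimension $c'\geq k$. Such a class has weight $\sum m_a$ and codimension $c'-k+\sum m_a$, so it lies in $\cW$.

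If $k>c$ we use induction on $k$ and Prop.~\ref{nori}. A pull-back from $\cC^{k-1}$ contributes zero, because $\pr_*\kappa_a=0$. The push-forward of a class $\gamma'$ from the diagonal $x_a=x_b$ contributes $\Phi(\gamma';\kappa_a\kappa_b,\ldots)$. Write $\kappa_a\kappa_b=\kappa+[p_0]\cdot\pr_*(\kappa_a\kappa_b)$, so that $\pr_*\kappa=0$. The first term gives an instance of the claim for $(c-1,k-1)$. The second gives an element of $\cP$ times an instance for $(c-1,k-2)$, obtained by restricting $\gamma'$ to the section. Both pairs satisfy the inequality, and the claim follows.

Now take $c=i$ and $k=2i-j$, so that $3c-k=i+j<g$. Let $\sigma\colon\cC^k\to\cJ$ be the sum map. Then
$$
\Phi(\sigma^*\Gamma;\ell,\ldots,\ell)=\pm k!\,\Gamma\, .
$$
To see this, let $h\colon \cJ\to B$ be the structure map, and decompose $Rh_*\Q=\oplus_m\, R^mh_*\Q[-m]$ by weights. The operation on the left is an endomorphism of $Rh_*\Q$ with image in the summand of weight $k$. On that summand it is determined by its effect on a fibre. There it is the composite $\wedge^kH^1\to(H^1)^{\otimes k}\to\wedge^kH^1$, up to sign. The theorem now follows from the claim.
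\end{proof}

\section{Specialization, and the completeness theorem}\label{final}

We now map the Hodge classes of a family of Jacobians to the algebra $\bA$, and deduce Theorems \ref{intro-main} and~\ref{intro-taut}.
\bigskip

Fix elliptic curves $E_1,\ldots,E_g$ and put $J_0=\prod E_l$. Choose $a_l\in H^{0,1}(E_l)$ and $b_l\in H^{1,0}(E_l)$ such that $a_lb_l$ is the class of a point. Let $\tau_l$ be the holomorphic form on $E_l$ for which the Poincar\'e class on $E_l\times E_l$ has component $\tau_l\otimes a_l$ in $H^{1,0}\otimes H^{0,1}$. Then $\bA=\wedge^*\langle\tau_1,\ldots,\tau_g\rangle\otimes H^*(J_0,\C)$, and $\cF$ and $[N]^*$ act on it through the second factor.

On $H^*(E_l)$ the Fourier transform sends $1$ to $-\theta_l$ and $\theta_l$ to $1$, and it is $\pm\id$ on $H^1$, the sign depending only on conventions. So on $\bA$ it equals $e^{-P_1}e^Le^{-P_1}$, possibly composed with $[-1]^*$. By Lemma~\ref{stable}, \emph{$\cF$ preserves $\bM$ and $\bM^+$.}

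\begin{prop}\label{special}
Let $\cC\to B$ be a pointed family as in Section~\ref{hodge}, with $B\to\cM_{g,1}$ dominant. There is a ring homomorphism $\rho\colon\Hdg^*(\cJ)\to\bA$, commuting with $\cF$, such that
$$
\rho(p_n)=-P_n\qquad\text{and}\qquad\rho(\cW^+)\subset\bE^+\, .
$$
\end{prop}

\begin{proof}
We may replace $B$ by a generically finite cover of an open subset. So assume that $B$ is the complement of a simple normal crossing divisor $\cup\, Z_\nu$ in a smooth quasi-projective variety $\tilde B$, with a proper surjective map to the stack $\cM_{g,1}^{\mathrm{ct}}$ of pointed curves of compact type. The Jacobian extends to a principally polarized abelian scheme $\tilde\cJ$ over $\tilde B$, and the Abel--Jacobi map extends too.

Let $X=\prod_l(E_l\setminus\{0\})$. To $(e_1,\ldots,e_g)\in X$ attach the chain obtained by gluing $e_l\in E_l$ to $0\in E_{l+1}$ for $l<g$, marked at $0\in E_1$. This defines a map $X\to\cM^{\mathrm{ct}}_{g,1}$. It lifts to $X'\to\tilde B$ for some nonempty connected $X'$ \'etale over $X$. The pull-back of $\tilde\cJ$ is $X'\times J_0$. Fix $x\in X'$; the $\tau_l$ are a basis of the cotangent space at $x$.

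Given $\gamma\in\Hdg^c(\cJ)$, extend it to a Hodge class on $\tilde\cJ$ and pull back. The result lies in
$$
\oplus_s\; W_sH^s(X')\otimes H^{2c-s}(J_0)\, .
$$
Project $W_sH^s(X',\C)$ to its part of type $(s,0)$. This part is the space of holomorphic $s$-forms on a smooth compactification, and is unchanged when $X'$ is shrunk. Evaluating the forms at $x$ defines $\rho(\gamma)\in\bA$.

Two extensions of $\gamma$ differ by Gysin images from the divisors $\tilde\cJ|_{Z_\nu}$. Such a class pulls back to zero over a dense open subset of $X'$. This is clear if $X'$ does not map into $Z_\nu$. Otherwise the pull-back is a multiple of $c_1(\cO(Z_\nu))|_{X'}$, which vanishes on an open subset. So $\rho$ is well defined. It is multiplicative by construction. It commutes with $\cF$ and $[N]^*$, since these operators are defined over $\tilde B$ and commute with base change.

If $\gamma$ has codimension $c$ and weight $k$, then $\rho(\gamma)$ lies in $\wedge^{2c-k}\langle\tau_l\rangle\otimes H^{k-c,c}(J_0)$. This space is zero for $k<c$, and is contained in $\bE^+$ for $k=c>0$. Hence $\rho(\cW^+)\subset\bE^+$.

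The Abel--Jacobi image of the chain is the sum, over $l$, of the translates of $E_l\subset J_0$ by $e_1+\cdots+e_{l-1}$. We have $\cF[E_l]=-\theta_l$. Translation by a section multiplies the Fourier transform by the exponential of the corresponding Poincar\'e class, and for the section $e_i$ this class contributes $\eps_i$. So $\rho(\sum p_n)=-\sum_l\theta_l\exp(f_l)$.
\end{proof}

Let $\cT\subset\CH(J)$ be the subalgebra generated by the $p_n$ and $\Pic^0(J)$, and let $\cN_0=\Pic^0(J)\cdot\cT$. The Fourier transform of a point has the form $e^\xi$ with $\xi\in\Pic^0(J)$. It follows that $\cF$ maps $\TCH_*(J)$ isomorphically to $\cT$, and the ideal $\mathfrak a$ of Theorem~\ref{intro-taut} to $\cN_0$. Clearly $\cN_0\subset\cN$. The next lemma records what Polishchuk's argument gives for an arbitrary curve.

\begin{lem}\label{easy}
If $Q\in I_g$ then $Q(p)\in\cN_0$.
\end{lem}

\begin{proof}
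The ideal $\mathfrak a$ is spanned by the differences $t_aZ-Z$, where $t_a$ is a translation and $Z=[n_1]_*[C]*\cdots*[n_r]_*[C]$ with $r\geq0$. The formula for $\theta\cdot Z$ in \cite{P}, Section~2.1, holds modulo $\mathfrak a$, as its proof only replaces divisors on $C$ by divisors of the same degree. For $\xi\in\Pic^0(J)$ we have $\xi\cdot Z\in\mathfrak a$, because $\xi$ pulls back on $C^r$ to a sum of divisors of degree $0$ from the factors. Since $\theta\cdot t_aZ=t_a(\theta\cdot Z+\xi\cdot Z)$ for some such $\xi$, we get $\theta\cdot\mathfrak a\subset\mathfrak a$.

So the operator $U=\cF\circ p_1\circ\cF^{-1}$ preserves $\cN_0$, and the formal computation in \cite{P}, Section~2.2, gives $U\bigl(Q(p)\bigr)\equiv(DQ)(p)$ modulo $\cN_0$. Finally, the monomials that define $I_g$ give $0$-cycles of degree $0$, or zero. These lie in $\cN_0$, since each point of $J$ has class $(\theta+\xi)^g/g!$ for some $\xi\in\Pic^0(J)$.
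\end{proof}

\begin{thm}\label{main}
Let $C$ be very general. For $Q\in\Q[x]$ the following are equivalent:
\textup{(a)} $Q\in I_g$; \textup{(b)} $Q(p)\in\cN_0$; \textup{(c)} $Q(p)\in\cN$.
\end{thm}

\begin{proof}
It remains to show that (c) implies (a). A change of $p_0$ multiplies $\cF[C]$ by some $e^\xi$. It therefore affects neither $\cS$, nor $\cN$, nor the $p_n$ modulo $\cN$. So we may assume that $(C,p_0)$ is very general.

By (c), $Q(p)$ is obtained by sums, products and Fourier transforms from finitely many of the generators of $\cS$ and $\cN$. Write each generator $y\in\CH^i_{(j)}(J)$ of $\cN$ that occurs, with $i+j<g$, as $\Gamma|_{t_1}-\Gamma|_{t_0}$. Here $\Gamma\in\CH^i(J\times T)$, and $T$ is a smooth connected quasi-projective variety.

All these data, and the identities between them, are defined over a finitely generated extension of $\overline\Q$. Spread them out, shrink the base, and extend scalars to $\C$. We obtain a general pointed family over a base $B$ that dominates $\cM_{g,1}$. Each $T$ gives a smooth morphism $B'\to B$ with connected fibres and two sections $t_0$, $t_1$. Pass to cohomology classes, and let $\rho$ be as in Prop.~\ref{special}.

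By Thm.~\ref{structure}, the generators of $\cS$ that occur have classes in $\cP$; those from $\Pic^0(J)$ even lie in $\cW^+$. So $\rho$ maps the former into $\bM$ and the latter into $\bM^+$.

Now consider $y=t_1^*\Gamma-t_0^*\Gamma$. We may replace the class of $\Gamma$ by its component of weight $2i-j$. The family over $B'$ is again general. So Thm.~\ref{structure} gives
$$
\Gamma=Q_0(p)+\sum_\nu w_\nu\,Q_\nu(p)\, ,
$$
with $Q_0,Q_\nu\in\Q[x]$ and with $w_\nu$ in the space $\cW^+$ of the family over $B'$. The $p_n$ are pulled back from $B$. Hence
$$
y=\sum_\nu\,(t_1^*w_\nu-t_0^*w_\nu)\,Q_\nu(p)\ \in\ \cW^+\cdot\cP\, ,
$$
and $\rho(y)\in\bM^+$.

The ring $\bM$ and its ideal $\bM^+$ are stable under $\cF$, and $\rho$ respects products and $\cF$. It follows that $Q(-P_1,-P_2,\ldots)=\rho\bigl(Q(p)\bigr)$ lies in $\bM^+$. By Thm.~\ref{model}, $Q(-x_1,-x_2,\ldots)\in I_g$. The ideal $I_g$ is homogeneous for the number of factors of a monomial, because $D$ lowers this number by one. So $Q\in I_g$.
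\end{proof}

\begin{cor}\label{taut}
For very general $C$ we have $\TCH_*(J)/\mathfrak a\cong R_g$ and $\TCH_*(\Cbul)/\mathfrak b\cong R_g[t,u]$.
\end{cor}

\begin{proof}
The first quotient is isomorphic under $\cF$ to $\cT/\cN_0$. This ring is generated by the $p_n$, and Thm.~\ref{main} identifies it with $R_g$.

By \cite{MP}, Lemma~8.4 and Thm.~8.5, the ring $\TCH_*(\Cbul)$ is a polynomial ring in $t=[p_0]$ and $u=[C]$ over a subring that maps isomorphically to $\TCH_*(J)$. For each divisor $a$ on $C$, this subring contains the classes
$$
\Gamma_n(a)=\sum_k(-1)^k\binom nk t^k\,\Delta_{n-k,*}(a)\, .
$$
For $\deg a=0$ these classes generate $\mathfrak b$, by triangularity, and their images generate $\mathfrak a$. So $\TCH_*(\Cbul)/\mathfrak b\cong(\TCH_*(J)/\mathfrak a)[t,u]$.
\end{proof}

\begin{rem}
The inequality $i+j<g$ enters only through Thm.~\ref{structure}. Polishchuk's conjecture would follow in full from the statement that $\rho$ maps the spread of every algebraically trivial cycle into $\bM^+$. We do not know whether this is true.
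\end{rem}

\begin{thebibliography}{CDF}

\bibitem[B]{B} A.~Beauville, \emph{Algebraic cycles on Jacobian varieties}, Compos. Math. 140 (2004), 683--688.

\bibitem[Ce]{Ce} G.~Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann. of Math. 117 (1983), 285--291.

\bibitem[CDF]{CDF} P.-E.~Chaput, D.~Dos Santos Ferreira, V.~F\'eray, \emph{Functionals commuting with reparametrizations}, arXiv:2611.30506.

\bibitem[CF]{CF} T.~Church, B.~Farb, \emph{Parameterized Abel--Jacobi maps and abelian cycles in the Torelli group}, J. Topol. 5 (2012), 15--38.

\bibitem[D]{D} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971), 5--57, and 44 (1974), 5--77.

\bibitem[De]{De} J.-P.~Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. 62, Part 2 (1997), 285--360.

\bibitem[Do]{Do} V.~Dotsenko, \emph{Twisted logarithmic de Rham complexes and the rational hit conjecture}, arXiv:2610.26028.

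\bibitem[Dr]{Dr} L.~Drakengren, \emph{A nonvanishing zero-cycle on the $n$-fold product of a very general curve}, arXiv:2612.34303.

\bibitem[F]{F} N.~Fakhruddin, \emph{Algebraic cycles on generic abelian varieties}, Compositio Math. 100 (1996), 101--119.

\bibitem[FF]{FF} B.~Feigin, D.~Fuchs, \emph{Homology of the Lie algebra of vector fields on the line}, Funct. Anal. Appl. 14 (1980), 201--212.

\bibitem[GK]{GK} G.~van der Geer, A.~Kouvidakis, \emph{Cycle relations on Jacobian varieties}, Compos. Math. 143 (2007), 900--908.

\bibitem[H]{H} F.~Herbaut, \emph{Algebraic cycles on the Jacobian of a curve with a linear system of given dimension}, Compos. Math. 143 (2007), 883--899.

\bibitem[MP]{MP} B.~Moonen, A.~Polishchuk, \emph{Algebraic cycles on the relative symmetric powers and on the relative Jacobian of a family of curves.~II}, arXiv:0805.3621.

\bibitem[N]{N} M.~Nori, \emph{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993), 349--373.

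\bibitem[P]{P} A.~Polishchuk, \emph{Universal algebraic equivalences between tautological cycles on Jacobians of curves}, Math. Z. 251 (2005), 875--897.

\bibitem[V]{V} C.~Voisin, \emph{Infinitesimal invariants for cycles modulo algebraic equivalence and $1$-cycles on Jacobians}, arXiv:1304.4095.

\bibitem[Y]{Y} Q.~Yin, \emph{On a result of Green and Griffiths}, arXiv:1302.6378.

\end{thebibliography}

\end{document}
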